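\documentclass[a4paper,12pt]{amsart}
\usepackage[a4paper,margin=2.8cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\mathbb{E}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\un}{\mathbf{1}}

\title{Creeping and increasing subsequences of random walks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The greedy way to extract an increasing subsequence from a random walk is to follow its ladder points. We show that it gives the right growth exponent if and only if the scaling limit of the walk creeps. We first prove that for a real walk attracted to a non monotone stable process, or a walk in $\R^d$ attracted to standard Brownian motion, the longest increasing subsequence of the first $n$ terms has length $n^{\gamma+o(1)}$ almost surely, where $\gamma$ only depends on the limit. Then we compare $\gamma$ with the greedy exponent. For the planar simple random walk we obtain $1/3<\gamma<1/2$, and in dimension $d$ we obtain $1/\gamma=d+O(\log d)$. This answers two questions of Angel, Balka and Peres. For symmetric $\alpha$-stable steps we obtain $\gamma>1/2$ for every $\alpha<2$, which Pemantle and Peres had proved for small $\alpha$. As an application, $\gamma$ is the largest Hausdorff dimension of a set on which the limit process is increasing.
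\end{abstract}

\maketitle

\section{Introduction}\label{int}

Let $S$ be a random walk in $\R^d$ and order $\R^d$ coordinatewise. The length of the longest increasing subsequence of its first $n$ terms is
\begin{equation}\label{defL}
L_n=\max\{k:\ S_{i_1}\le\dots\le S_{i_k}\ \mbox{for some}\ 1\le i_1<\dots<i_k\le n\}\,.
\end{equation}
Angel, Balka and Peres \cite{abp} initiated the study of this quantity. For centred real walks with finite variance, they proved that $L_n=n^{1/2+o(1)}$ with high probability. The exponent $1/2$ is already achieved by the greedy algorithm, which always takes the first available point. In dimension $d\ge2$, this algorithm collects about $n^{\rho_d}$ points, where $\rho_2=1/3$, and the only upper bound in \cite{abp} is the bound $n^{1/2+o(1)}$ inherited from one coordinate. The order of $L_n$ for $d\ge2$ is one of the two central open problems stated in Section 5 of \cite{abp}. Two specific questions are asked there: whether the greedy exponent can be improved, and whether there is an upper bound $n^{C_d+o(1)}$ with $C_d\to0$ as $d\to\infty$.\\

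A similar problem arises for real walks with heavy tails. If the steps are symmetric and continuous, the greedy algorithm always collects about $\sqrt n$ points. Pemantle and Peres \cite{pp} showed that $L_n$ lies between $n^{0.690}$ and $n^{0.815}$ for the so-called ultra-fat tailed walk, and they obtained an exponent larger than $1/2$ for symmetric $\alpha$-stable steps when $\alpha$ is sufficiently small. The simulations of \cite{me}, \cite{msh} and \cite{mf} point to an exponent which varies with the tail index and is close to $0.685$ for Cauchy steps. To our knowledge, the existence of this exponent has not been proved, nor has the strict inequality for all $\alpha<2$.\\

Our formulation in terms of creeping was suggested by the work of Chaumont and Pellas \cite{cp} on the creeping of L\'evy processes through monotone curves. We use none of their theorems, but our arguments resemble two of their ideas. The first is to read the contact between a path and a monotone curve on the joint process of ladder times and ladder heights, where everything depends on whether this process creeps or jumps. The second is to replace the curve by a staircase of boxes, to count the contact from below and from above, and to control the difference by the occupation measure of the boxes.\\

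In the present setting, the boxes are the ranges of the limit process over unit time intervals. Chains of boxes which are strictly ordered bound $L_n$ from below, and chains of boxes which may overlap bound it from above. We prove that both counts have the same exponent $\gamma$, and we deduce that $L_n=n^{\gamma+o(1)}$ throughout the domain of attraction, see Theorem \ref{exist}. The greedy subsequence is the ladder process itself. When it creeps, it uses all the available height and its exponent is optimal. When it jumps, it leaves large boxes in which a later excursion of the path can place a longer subsequence. The resulting gain can be repeated at every scale, and it raises the exponent, see Theorem \ref{dich}. Finally, Theorem \ref{high} shows that $\gamma<1/2$ as soon as $d\ge2$ and that $\gamma\sim1/d$ in high dimension. Both questions of \cite{abp} therefore have a positive answer. We do not obtain a closed formula for $\gamma$ when the limit does not creep.\\

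The next section contains the statements. Examples are discussed in Section \ref{examples}, and Section \ref{appli} deals with the sets on which the limit process is increasing. Sections \ref{proof1}, \ref{proof2} and \ref{proof3} are devoted to the proofs of the three theorems.

\section{Main results}\label{main}

\subsection{Existence and universality of the exponent}
For $x,y\in\R^d$, we write $x\le y$ (resp.~$x<y$) if this inequality holds in every coordinate. Infima and suprema are also taken coordinatewise. We set $\un=(1,\dots,1)$ and we denote the Euclidean norm by $|\cdot|$. Throughout, $X$ is a strictly $\alpha$-stable L\'evy process issued from $0$, of one of the following two types:
\begin{itemize}
\item[(A)] $d=1$, $\alpha\in(0,2]$ and $0<\p(X_1>0)<1$;
\item[(B)] $d\ge2$, $\alpha=2$ and $X$ is a standard Brownian motion in $\R^d$.
\end{itemize}
A random walk $S$ is said to be attracted to $X$ if $S_n/b_n$ converges in law to $X_1$ for some constants $b_n>0$. Since (\ref{defL}) is not affected by rescaling the coordinates, case (B) covers all centred walks with a non degenerate diagonal covariance matrix.

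We call the intervals $I_j=[j-1,j]$, $j\ge1$, \emph{blocks}. Let $j_1<\dots<j_k$. The corresponding blocks form a \emph{separated chain} if
\[\inf_{I_{j_{i+1}}}X>\sup_{I_{j_i}}X+\un\,,\qquad 1\le i<k\,.\]
They form a \emph{loose chain} if there are times $t_i\in I_{j_i}$ such that
\[X_{t_{i'}}>X_{t_i}-\un\,,\qquad 1\le i<i'\le k\,.\]
The $X_{t_i}$'s are then called the points of the chain. Let $N^-(M)$ and $N^+(M)$ be the largest sizes of a separated chain and of a loose chain among $I_1,\dots,I_M$. Clearly $1\le N^-(M)\le N^+(M)\le M$.

\begin{theorem}\label{exist}
Let $X$ be of type {\rm(A)} or {\rm(B)}.
\begin{itemize}
\item[$1.$] There is a constant $\gamma=\gamma(X)$ such that
\[\lim_{M\to\infty}\frac{\log\e N^-(M)}{\log M}=\lim_{M\to\infty}\frac{\log\e N^+(M)}{\log M}=\gamma\,.\]
\item[$2.$] For every random walk attracted to $X$, almost surely,
\begin{equation}\label{lim}
\lim_{n\to\infty}\frac{\log L_n}{\log n}=\lim_{n\to\infty}\frac{\log\e L_n}{\log n}=\gamma\,.
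\end{equation}
The same holds if the inequalities between the $S_i$'s in $(\ref{defL})$ are strict.
\end{itemize}
\end{theorem}

\noindent The proof gives bounds on $\gamma$ from both sides in terms of a single large value of $M$, see (\ref{low}) and (\ref{up}). We do not know whether $\e L_n$ is within constant factors of $n^\gamma$ for the simple random walk in dimension $d\ge2$.

\subsection{Creeping and the greedy exponent}
The greedy algorithm for $X$ produces the ladder times and ladder heights
\[\tau_0=0\,,\qquad\tau_{k+1}=\inf\{t>\tau_k:X_t\ge X_{\tau_k}+\un\}\,,\qquad H_k=X_{\tau_k}\,.\]
The sequence $(\tau_k,H_k)$ is a random walk whose coordinates are all increasing. It is known that there are $\rho\in(0,1)$ and positive constants $c,C$ such that
\begin{equation}\label{tail}
ct^{-\rho}\le\p(\tau_1>t)\le Ct^{-\rho}\,,\qquad t\ge1\,.
\end{equation}
In case (A), $\rho=\p(X_1>0)$, see Proposition VIII.2 in \cite{be}. In case (B), $\rho=\rho_d$ is the exit exponent of the cone $\R^d\setminus[0,\infty)^d$, see \cite{bs}, and $\rho_d\le\rho_2=1/3$. The number of ladder times before $t$ is of order $t^\rho$, so we call $\rho$ the greedy exponent.

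We say that $X$ \emph{creeps} if $\p(H_1=\un)>0$. In case (A), this is the usual upward creeping, which holds if and only if $X$ has no positive jumps, that is $\alpha\rho=1$. In case (B), points are polar and $X$ does not creep.

\begin{theorem}\label{dich}
Let $X$ be of type {\rm(A)} or {\rm(B)}. Then $\gamma<1$ and $\gamma\le1/\alpha$. Moreover:
\begin{itemize}
\item[$1.$] If $X$ creeps, then $\gamma=\rho=1/\alpha$.
\item[$2.$] If $X$ does not creep, then $\gamma>\rho$.
\end{itemize}
\end{theorem}

\noindent A symmetric stable process with index $\alpha<2$ has positive jumps and satisfies $\rho=1/2$. Hence the result of \cite{pp} on stable steps extends to all indices and to the whole domain of attraction.

\begin{corollary}\label{sym}
Let $S$ be a real random walk attracted to a symmetric stable process with index $\alpha\in(0,2)$. Then $L_n=n^{\gamma+o(1)}$ almost surely, where $\gamma$ only depends on $\alpha$ and $\gamma>1/2$.
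\end{corollary}

\noindent We leave open the question of whether $\gamma<1/\alpha$ when $1<\alpha<2$ and $X$ has positive jumps.

\subsection{Random walks in higher dimension}
In case (B), we write $\gamma_d$ for $\gamma$. Since the projection of an increasing sequence is increasing, $\gamma_d$ is non increasing in $d$.

\begin{theorem}\label{high}
\mbox{}
\begin{itemize}
\item[$1.$] For all $d\ge2$, we have $\rho_d<\gamma_d<1/2$. In particular, $1/3<\gamma_2<1/2$.
\item[$2.$] There is an absolute constant $C$ such that for all $d\ge2$,
\begin{equation}\label{asym}
d-5\log_2d-C\le\frac1{\gamma_d}\le d+2\log_2d+C\,.
\end{equation}
\end{itemize}
\end{theorem}

\noindent Thus neither of the two exponents in \cite{abp} is sharp, in any dimension $d\ge2$. The margins which our proofs give in part 1.~are very small.

\section{Examples}\label{examples}

a) The simple random walk on $\mathbb{Z}^d$, $d\ge2$, is attracted to standard Brownian motion. Its longest increasing subsequence has length $n^{\gamma_d+o(1)}$ almost surely. The two questions of \cite{abp} are answered by $\gamma_d>\rho_d$ and by (\ref{asym}), which shows that the best possible choice of $C_d$ is equivalent to $1/d$.\\

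b) Let the steps have Student's law with parameter $\nu$, as in \cite{msh}. If $\nu<2$, then Corollary \ref{sym} applies with $\alpha=\nu$. If $\nu\ge2$, then the walk is attracted to linear Brownian motion and $\gamma=1/2$. This includes the case $\nu=2$, where the variance is infinite. So the exponent leaves the value $1/2$ exactly at $\nu=2$.\\

c) Let the steps be real, centred and bounded from above, with a regularly varying left tail of index $-\alpha$, where $1<\alpha<2$. Then $X$ creeps and $L_n=n^{1/\alpha+o(1)}$. Since $-X$ does not creep, the exponent of the longest decreasing subsequence is larger than $1-1/\alpha$. More generally, in case (A), the Erd\H{o}s--Szekeres theorem gives $\gamma(X)+\gamma(-X)\ge1$, and Theorem \ref{dich} shows that equality holds only for $\alpha=2$.

\section{Application: monotone restrictions of stable processes}\label{appli}

Linear Brownian motion is not monotone on any set of dimension larger than $1/2$. This was proved in \cite{bp} for the Hausdorff dimension and in \cite{abmp} for the upper Minkowski dimension. The next result identifies the corresponding threshold for $X$. For planar Brownian motion, it lies strictly between $1/3$ and $1/2$.

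\begin{proposition}
Let $X$ be of type {\rm(A)} or {\rm(B)}. Then almost surely:
\begin{itemize}
\item[$1.$] Every subset of $[0,1]$ on which $X$ is non decreasing has upper Minkowski dimension at most $\gamma$.
\item[$2.$] There is a compact subset of $[0,1]$ with Hausdorff dimension $\gamma$ on which $X$ is strictly increasing.
\end{itemize}
\end{proposition}
\begin{proof}
We use the tail bounds of Lemma \ref{conc} below. If $X$ is non decreasing on $A$, then the closed dyadic intervals of length $2^{-k}$ which meet $A$ form a loose chain for the rescaled process $(2^{k/\alpha}X_{2^{-k}t})$. By Theorem \ref{exist} and the Borel--Cantelli lemma, their number is at most $2^{k(\gamma+o(1))}$, simultaneously for all such sets $A$. This proves part 1.

Set $\delta_k=2^{-k(k+1)/2}$ and $\nu_k=\lceil\e N^-(2^k)/(4k^3)\rceil=2^{k(\gamma+o(1))}$. For large $k$, we have $\p(N^-(2^k)<\nu_k)\le e^{-ck^3}$. By scaling and the Borel--Cantelli lemma, almost surely for all large $k$, every dyadic interval of length $\delta_{k-1}$ in $[0,1]$ contains $\nu_k$ closed dyadic intervals of length $\delta_k$ over which the ranges of $X$ are strictly ordered. Starting from one interval and iterating this selection, we obtain a Cantor set on which $X$ is strictly increasing. Its natural measure gives mass $\delta_k^{\gamma+o(1)}$ to each selected interval of length $\delta_k$. Since $\log\delta_{k+1}\sim\log\delta_k$, the mass distribution principle shows that its dimension is at least $\gamma$. Equality follows from part 1.
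\end{proof}

\section{Proof of Theorem \ref{exist}}\label{proof1}

Unless otherwise stated, $c$ and $C$ are positive constants which only depend on the law of $X$ and may change from line to line. The oscillation of $X$ over an interval $I$ is $\sup_{s,t\in I}|X_t-X_s|$. We set
\[\gamma^\pm=\limsup_{M\to\infty}\frac{\log\e N^\pm(M)}{\log M}\,,\]
and we fix an integer $r_0$ such that $\p(\sup_{t\le2}|X_t|\le r_0)\ge1/2$.

\subsection{Preliminary lemmas}
The stopping time argument in the first lemma is taken from Section 2 of \cite{abp}.

\begin{lemma}\label{conc}
Let $\xi_1,\xi_2,\dots$ be i.i.d.~random elements and let $Z(i,j)=f_{j-i}(\xi_{i+1},\dots,\xi_j)$, for some measurable functions $f_n$. Assume that $Z(i,i)=0$, $Z(i,i+1)=1$ and
\[\max(Z(i,j),Z(j,l))\le Z(i,l)\le Z(i,j)+Z(j,l)\,,\qquad i\le j\le l\,.\]
Set $Z_n=Z(0,n)$ and $z_n=\e Z_n$. Then for all integers $n,k\ge1$:
\begin{itemize}
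\item[$1.$] $\p(Z_n\ge k(h+1))\le\p(Z_n\ge h)^k$ for all $h>0$. Hence $\p(Z_n\ge3kz_n)\le2^{-k}$.
\item[$2.$] If $k\le n$, then $\p(Z_n<z_n/(4k))\le e^{-ck}$, where $c>0$ is an absolute constant.
\end{itemize}
\end{lemma}
\begin{proof}
Let $\sigma_0=0$ and $\sigma_{j+1}=\inf\{i>\sigma_j:Z(\sigma_j,i)\ge h\}$. Then $Z(\sigma_j,\sigma_{j+1})<h+1$. By subadditivity, $Z_n\ge k(h+1)$ implies $\sigma_k\le n$, and this has probability at most $\p(\sigma_1\le n)^k$. The second bound of part 1.~follows by taking $h=2z_n$, since $z_n\ge1$.

Part 1.~gives $\e Z_m^2\le Cz_m^2$, so that $\p(Z_m\ge z_m/2)\ge c$ by the Paley--Zygmund inequality. For $m=\lfloor n/k\rfloor$, subadditivity gives $z_m\ge z_n/(2k)$. Since $Z_n$ is at least the maximum of $k$ independent copies of $Z_m$, part 2.~follows.
\end{proof}

This lemma applies to $N^-$, to $N^+$, to $L_n$ and to its strict version. We will use the following notation. Let $Z$ be a random variable and $z$ a positive number, both depending on $M$ and possibly on other parameters. We write $Z\prec z$ if for all $\varepsilon,A>0$, we have $\p(Z>M^\varepsilon z)\le M^{-A}$ for all large $M$, uniformly in the parameters. By a union bound, such estimates hold simultaneously over any family whose size is polynomial in $M$, for instance over all time shifts by at most $M$ blocks. Lemma \ref{conc} gives
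\begin{equation}\label{Npm}
N^\pm(U)\prec U^{\gamma^\pm}\,,\qquad1\le U\le M\,.
\end{equation}

\begin{lemma}\label{greedy}
We have $\gamma^-\ge\rho$.
\end{lemma}
\begin{proof}
From (\ref{tail}) and Markov's inequality,
\begin{equation}\label{tauk}
\p(\tau_k>t)\le k\,\e(\tau_1\wedge t)/t\le Ckt^{-\rho}\,,\qquad t\ge1\,.
\end{equation}
Let $q=2r_0+2$. For each $k$ such that $\tau_{qk}\le M-2$ and $X$ stays within distance $r_0$ of $H_{qk}$ during $[\tau_{qk},\tau_{qk}+2]$, choose a block contained in this interval. These blocks form a separated chain. By the strong Markov property and (\ref{tauk}), $\e N^-(M)\ge\frac12\sum_k\p(\tau_{qk}\le M-2)\ge cM^\rho$ for $M\ge3$.
\end{proof}

The next lemma bounds the occupation of a box.

\begin{lemma}\label{occup}
Let either $m=1$ and $Y$ be of type {\rm(A)}, or $m=\alpha=2$ and $Y$ be a planar Brownian motion. Let $V(U,w)$ be the maximum, over all cubes $Q\subset\R^m$ with side $w$, of the number of blocks among $I_1,\dots,I_U$ during which $Y$ visits $Q$. Then for $1\le U\le M$ and $1\le w\le M^2$,
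\[V(U,w)\prec w^mU^{(1-m/\alpha)^+}\,.\]
\end{lemma}
\begin{proof}
Fix a closed cube $Q$ with side $2w$. If $Y$ visits $Q$ during $I_j$, then by the strong Markov property, $Y_j$ is within distance $r_0$ of $Q$ with conditional probability at least $1/2$. The density of $Y_j$ is bounded by $Cj^{-m/\alpha}$. Hence, from any starting point, the expected number of blocks among the first $U$ during which $Q$ is visited is at most $v=Cw^mU^{(1-m/\alpha)^+}\log(2U)$. By the Markov property, this number is at least $k\lceil2v\rceil$ with probability at most $2^{-k}$.

Now recall that $\p(\sup_{t\le1}|Y_t|>x)\le Cx^{-\alpha}$. So for every $A$ there is $A'$ such that $\sup_{t\le M}|Y_t|\le M^{A'}$ outside an event of probability $M^{-A}$. It is then enough to consider polynomially many cubes $Q$, and a union bound ends the proof.
\end{proof}

A loose chain is said to be \emph{$w$-flat} if, for some $i$, the $i$-th coordinates of all its points lie in an interval of length $w$. Such chains are the main obstacle to separation. The next lemma shows that they cannot grow faster than separated chains.

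\begin{lemma}\label{flat}
For $1\le U,w\le M$, the largest size of a $w$-flat loose chain among $I_1,\dots,I_U$ is $\prec w^2U^{\gamma^-}$.
\end{lemma}
\begin{proof}
In case (A), we have $(1-1/\alpha)^+\le\rho$, see Section VIII.1 in \cite{be}. The result then follows from Lemmas \ref{greedy} and \ref{occup}.

In case (B), we may assume by symmetry that the chain is flat in the first coordinate. We may also assume that the oscillation of $X$ over each of the first $M$ blocks is at most $\log M$, since this fails with probability at most $CMe^{-c\log^2M}$. Set $s=w+6\log M$ and cut the chain into consecutive runs as follows. The first run starts at the first point. If a run starts at the point $x$, then the next one starts at the first later point $y$ such that $y_i\ge x_i+s$ for all $i\ge2$.

For each point $y$ in the run of $x$, there is $i\ge2$ such that $x_i-1<y_i<x_i+s$. Hence $(y_1,y_i)$ lies in a square with side $s+1$ which only depends on the run and on $i$. By Lemma \ref{occup} applied to the processes $(X^1,X^i)$, every run has size $\prec w^2$.

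It remains to count the runs. The process
\[\widetilde X=\Big(\frac{X^2+X^1}{\sqrt2},\frac{X^2-X^1}{\sqrt2},X^3,\dots,X^d\Big)\]
is a standard Brownian motion. Between the first points of two successive runs, each of its coordinates increases by at least $(s-w)/\sqrt2$, which is larger than $2\log M+1$. So the first blocks of the runs form a separated chain for $\widetilde X$. By (\ref{Npm}), their number is $\prec U^{\gamma^-}$.
\end{proof}

\subsection{Proof of the equality $\gamma^+=\gamma^-$}
Assume that $\eta:=\gamma^+-\gamma^->0$. For an integer $T\le M$, gather the blocks into consecutive groups of $T$, which we call $T$-groups. The $T$-groups which contain a block of a given loose chain form a loose chain for $(T^{-1/\alpha}X_{Tt})$. Hence, by (\ref{Npm}),
\begin{equation}\label{groups}
\mbox{every loose chain among $I_1,\dots,I_M$ meets $\prec(M/T)^{\gamma^+}$ $T$-groups.}
\end{equation}
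Take $T=\lceil M^{\alpha\eta^2/8}\rceil$ and $r=T^{1/\alpha}$, so that $r^2\le CM^{\eta^2/4}$. Consider a loose chain of size $N^+(M)$. We bound its size in three steps.

\emph{Blocks with a large oscillation.} The number of blocks in a $T$-group over which the oscillation of $X$ exceeds $r$ is binomial, with mean at most $CTr^{-\alpha}=C$. It is therefore $\prec1$. By (\ref{groups}), the chain contains $\prec(M/T)^{\gamma^+}$ such blocks. We remove them.

\emph{Short runs.} Cut the remaining chain into consecutive runs: if a run starts at the point $x$, then the next one starts at the first later point $y\ge x+(2r+2)\un$. The first blocks of the runs form a separated chain, so there are $\prec M^{\gamma^-}$ runs. If the first and last blocks of a run are $I_j$ and $I_{j'}$, we call $j'-j+1$ its span. The runs with span at most $M^{\eta/2}$ contain altogether $\prec M^{\gamma^-+\eta/2}=M^{\gamma^+-\eta/2}$ blocks of the chain.

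\emph{Long runs.} Let $U$ be a power of $2$ such that $M^{\eta/2}/2\le U\le M$. The runs with span in $(U,2U]$ start in distinct $U$-groups. By (\ref{groups}), there are $\prec(M/U)^{\gamma^+}$ of them. Each point $y$ in the run of $x$ satisfies $x_i-1<y_i<x_i+2r+2$ for some $i$. So a run is the union of $d$ loose chains which are $(2r+3)$-flat, and by Lemma \ref{flat} its size is $\prec r^2U^{\gamma^-}$. These runs thus contain altogether
\[\prec r^2M^{\gamma^+}U^{-\eta}\le CM^{\gamma^+-\eta^2/4}\]
blocks of the chain. There are $O(\log M)$ values of $U$.

Adding the three contributions, we obtain $N^+(M)\prec M^{\gamma^+-\kappa}$ for some $\kappa\in(0,\gamma^+)$. Since $N^+(M)\le M$, it follows that $\e N^+(M)\le M^{\gamma^+-\kappa+o(1)}$. This contradicts the definition of $\gamma^+$. From now on, we set $\gamma=\gamma^+=\gamma^-$.

\subsection{Proof of the lower bound in (\ref{lim})}
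Set $a_n=\e L_n$. The arguments of this subsection and of the next one are the same for the strict version of $L_n$. By Theorem 16.14 in \cite{ka}, the convergence of $S_n/b_n$ to $X_1$ implies that $(S_{\lfloor nt\rfloor}/b_n)$ converges in law to $X$ in the Skorokhod topology. Using one copy of the walk for each $n$, we may assume that this convergence is almost sure.

Fix $M$ and cut $\{1,\dots,Mn\}$ into $M$ segments of $n$ consecutive indices. Since $X$ is a.s.~continuous at integer times, almost surely for all large $n$,
\begin{equation}\label{close}
\inf_{t\in I_j}|S_i/b_n-X_t|<1/4\,,\quad\mbox{for all $j\le M$ and all $i$ in the $j$-th segment.}
\end{equation}
Let $\nu_n^-$ be the largest size of a family of segments such that all the values of $S$ on each of them are strictly less than all its values on the following ones. By (\ref{close}), $\liminf_n\nu_n^-\ge N^-(M)$.

Set $k=\lceil\log^2M\rceil$ and let $n\ge k$. By Lemma \ref{conc}, outside an event of probability $Me^{-ck}$, every segment contains an increasing subsequence of length at least $a_n/(4k)$. Concatenating these subsequences and using $\nu_n^-\le M$, we obtain
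\[a_{Mn}\ge\frac{a_n}{4k}\left(\e\nu_n^--M^2e^{-ck}\right).\]
Fatou's lemma then shows that $\liminf_na_{Mn}/a_n\ge\e N^-(M)/(8k)$ when $M$ is large. Since $a_n$ is non decreasing, iteration gives
\begin{equation}\label{low}
\liminf_{n\to\infty}\frac{\log a_n}{\log n}\ge\frac{\log\e N^-(M)-\log(8\lceil\log^2M\rceil)}{\log M}\,.
\end{equation}
The upper limit of the right hand side, as $M\to\infty$, is $\gamma$.

The same concatenation applies to separated chains of $X$, with $n$-groups in place of segments and exact scaling in place of (\ref{close}). So (\ref{low}) also holds with $\e N^-(n)$ instead of $a_n$. Since $N^-\le N^+$ and $\gamma^+=\gamma$, this proves part 1.~of the theorem.

\subsection{Proof of the upper bound in (\ref{lim})}
Let $\nu_n^+$ be the largest number of segments met by an increasing subsequence, and let $L^{(j)}$ be the length of the longest increasing subsequence in the $j$-th segment. Then $L_{Mn}\le\nu_n^+\max_jL^{(j)}$. By (\ref{close}), $\limsup_n\nu_n^+\le N^+(M)$, and $\nu_n^+\le M$. Moreover, part 1.~of Lemma \ref{conc} gives, for $M\ge2$,
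\[\e\big(N^+(M)^2\big)\le C\big(\e N^+(M)\big)^2\quad\mbox{and}\quad\e\big(\max_{j\le M}(L^{(j)})^2\big)\le Ca_n^2\log^2M\,.\]
By the Cauchy--Schwarz inequality, $\limsup_na_{Mn}/a_n\le C\,\e N^+(M)\log M$. Therefore
\begin{equation}\label{up}
\limsup_{n\to\infty}\frac{\log a_n}{\log n}\le\frac{\log\e N^+(M)+\log(C\log M)}{\log M}\,,
\end{equation}
and we conclude that $a_n=n^{\gamma+o(1)}$. The almost sure statement follows from the two bounds of Lemma \ref{conc} with $k=\lceil\log^2n\rceil$ and the Borel--Cantelli lemma. \qed

\section{Proof of Theorem \ref{dich}}\label{proof2}

\subsection{Some facts on the ladder heights}
In case (A), the ladder height process of $X$ is a stable subordinator with index $\alpha\rho$, see Lemma VIII.1 in \cite{be}. It has the same position as $X$ at first passage above $1$, and this position is a.s.~$H_1$ because $0$ is regular for $(0,\infty)$. If $\alpha\rho=1$, the subordinator is a pure drift and $H_1=1$. If $\alpha\rho<1$, it has no drift and $H_1>1$ a.s., see Theorem III.4 in \cite{be}. The absence of creeping will be used in the following quantitative form.

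\begin{lemma}\label{jump}
If $X$ does not creep, then each coordinate $H_1^i$ of $H_1$ satisfies $\p(H_1^i\ge r)\ge cr^{-\alpha\rho}$ for all $r\ge1$.
\end{lemma}
\begin{proof}
In case (A), let $\mathcal U$ and $\pi$ be the renewal measure and the L\'evy measure of the ladder height process. The compensation formula gives $\p(H_1\ge r)\ge\mathcal U([0,1))\,\pi((r,\infty))=cr^{-\alpha\rho}$.

In case (B), let $e_r$ be the exit time of the ball with centre $0$ and radius $2r$. By (\ref{tail}) and the Markov property at time $r^2$, for all $D\ge2$,
\[c(Dr^2)^{-\rho}\le\p(\tau_1>Dr^2)\le\p(e_r<\tau_1)+Cr^{-2\rho}e^{-cD}\,.\]
Taking $D$ large, we obtain $\p(e_r<\tau_1)\ge cr^{-2\rho}$. Since $d\ge2$, Brownian motion started at distance $2r$ from the origin hits the ball $\{|x-2r\un|\le r\}$ before the ball $\{|x|\le r\}$ with probability at least $c$. The first ball is contained in $\un+[0,\infty)^d$. Hence $\p(|H_1|\ge r)\ge cr^{-2\rho}$, and the result follows since the coordinates of $H_1$ are positive and have the same law.
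\end{proof}

\subsection{Proof of the upper bounds and of part 1}
The size of a separated chain is at most one plus the oscillation of $X$ over $[0,M]$. When $\alpha>1$, this oscillation has mean $CM^{1/\alpha}$, so $\gamma\le1/\alpha$. When $\alpha\le1$, this bound is trivial. If $X$ creeps, then $\rho=1/\alpha$ and part 1.~follows from Lemma \ref{greedy}.

It remains to check that $\gamma<1$ in case (A). Take $S_i=X_i$ and consider three consecutive segments of $n$ indices. Let $R$ be a large constant. By the proof of Lemma \ref{conc} and by scaling, with probability at least $c$, we have $L^{(1)}\wedge L^{(3)}\ge a_n/2$ and the oscillations of $X$ over $[0,n]$ and $[2n,3n]$ are at most $Rn^{1/\alpha}$. Independently, $X_{2n}-X_n<-2Rn^{1/\alpha}$ with a positive probability which does not depend on $n$. When all these events occur, no increasing subsequence meets both the first and the third segment, so that $L_{3n}\le L^{(1)}+L^{(2)}+L^{(3)}-a_n/2$. Hence $a_{3n}\le(3-c)a_n$, which gives $\gamma<1$.

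\subsection{Proof of part 2}
We assume that $X$ does not creep. As in the work of van den Berg and Kesten \cite{vk} on first passage percolation, the strict inequality comes from a local improvement whose probability is bounded from below. Here the improvement is made at every scale.

Times $t_0<\dots<t_k$ are said to form a \emph{spaced sequence} of length $k$ if $X_{t_{i+1}}\ge X_{t_i}+\un$ for all $i<k$. Let $N(t)$ be the largest length of a spaced sequence in $[0,t]$. The blocks met by such a sequence form a loose chain. Within a block, consider the successive times at which $X$ has moved by $1/2$ since the previous such time. They form a renewal process, so their number has an exponential tail, and there is at most one $t_i$ between two of them. It follows from (\ref{Npm}) that
\begin{equation}\label{spaced}
N(M)\prec M^\gamma\,.
\end{equation}

For $i<j$, let $G(i,j)$ be the largest length of a spaced sequence which starts at $\tau_i$ and ends at $\tau_j$. Then $G(i,j)\ge j-i$ and $G(i,l)\ge G(i,j)+G(j,l)$. By the strong Markov property, $G(i,j)$ has the law of $G(0,j-i)$, and the variables attached to non overlapping ranges of indices are independent. The next lemma says that a length which is typical for $12\ell$ ladder steps has a fair chance of being reached in only $3\ell$ steps.

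\begin{lemma}\label{gain}
There are constants $p\in(0,1]$ and $D_0\ge1$ with the following property. If $\ell\ge d$ is an integer, $x>0$ and $\p(G(0,12\ell)\ge x)\ge3/4$, then
\[\p\big(N(D_0\ell^{1/\rho})\ge x\big)\ge1/2\qquad\mbox{and}\qquad\p(G(0,3\ell)\ge x)\ge p\,.\]
\end{lemma}
\begin{proof}
Set $T=\ell^{1/\rho}$. By (\ref{tauk}), we can choose $D_0$, independent of $\ell$, such that $\p(\tau_{12\ell}>D_0T)\le1/4$. This gives the first inequality. Using disjoint time intervals, we deduce that $\p(N(DT)<x)\le2^{-\lfloor D/D_0\rfloor}$ for all $D\ge1$. On the other hand, by (\ref{tail}),
\[\p(\tau_\ell>DT)\ge1-\big(1-cD^{-\rho}/\ell\big)^\ell\ge c_1D^{-\rho}\,,\]
for some constant $c_1>0$. Fix $D$ such that $2^{-\lfloor D/D_0\rfloor}\le c_1D^{-\rho}/4$. Then fix $R$ such that $\p(\sup_{t\le D}|X_t|>R)\le c_1D^{-\rho}/4$. Define
\[E_1=\{H_\ell\ge(R+1)T^{1/\alpha}\un\}\,,\qquad E_3=\{H_{3\ell}-H_{2\ell}\ge(R+1)T^{1/\alpha}\un\}\,,\]
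and let $E_2$ be the event that the following three conditions hold:
\begin{itemize}
\item[$(i)$] $\tau_{2\ell}>\tau_\ell+DT$;
\item[$(ii)$] $|X_t-H_\ell|\le RT^{1/\alpha}$ for all $t\in[\tau_\ell,\tau_\ell+DT]$;
\item[$(iii)$] $[\tau_\ell,\tau_\ell+DT]$ contains a spaced sequence of length at least $x$.
\end{itemize}
The event $E_j$ only depends on the increments of $X$ between $\tau_{(j-1)\ell}$ and $\tau_{j\ell}$, so the three events are independent. By the choice of $D$ and $R$, we have $\p(E_2)\ge c_1D^{-\rho}/2$.

To bound $\p(E_1)=\p(E_3)$, take $d$ disjoint sets of $\lfloor\ell/d\rfloor$ ladder steps among the first $\ell$. The event $E_1$ holds if, for each $i$, the $i$-th set contains a step whose $i$-th coordinate is at least $(R+1)T^{1/\alpha}$. By Lemma \ref{jump}, a given step has this property with probability at least $c(R+1)^{-\alpha\rho}/\ell$. Hence $\p(E_1\cap E_2\cap E_3)\ge p$, where $p>0$ depends neither on $\ell$ nor on $x$.

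On this intersection, every time $t$ of the sequence in $(iii)$ satisfies $0<t<\tau_{3\ell}$ and
\[\un\le H_\ell-RT^{1/\alpha}\un\le X_t\le H_\ell+RT^{1/\alpha}\un\le H_{3\ell}-\un\,.\]
We can thus add the times $0$ and $\tau_{3\ell}$ to this sequence, and $G(0,3\ell)\ge x$.
\end{proof}

Set $\varepsilon=p/4$ and fix an integer $K\ge\max(d,\varepsilon^{-3})$. Call a pair $(m,\theta)$ admissible if
\[\e\big(G(0,m)\wedge2\theta\big)\ge\theta\,.\]
The pair $(1,1)$ is admissible. We claim that if $(m,\theta)$ is admissible, then so is $(3Km,3K\theta(1+p/2))$.

By superadditivity, $G(0,jm)$ is at least a sum of $j$ independent copies of $G(0,m)\wedge2\theta$. Each of them has mean at least $\theta$ and variance at most $\theta^2$. By Chebyshev's inequality, for all $j\ge K$,
\begin{equation}\label{cheb}
\p\big(G(0,jm)\ge(1-\varepsilon)j\theta\big)\ge1-\frac1{\varepsilon^2j}\ge1-\varepsilon\,.
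\end{equation}
Taking $j=12K$, we see that Lemma \ref{gain} applies with $\ell=Km$ and $x=6K\theta$. Write $G=G(0,3Km)$ and $\theta'=3K\theta$. Then $\p(G\ge2\theta')\ge p$. Together with (\ref{cheb}) for $j=3K$, this gives
\[\e(G\wedge2\theta')\ge(1-\varepsilon)\theta'\,\p\big(G\ge(1-\varepsilon)\theta'\big)+\theta'\,\p(G\ge2\theta')\ge(1-2\varepsilon+p)\theta'\,.\]
The right hand side is $(1+p/2)\theta'$, and the claim follows.

So the pairs $m_k=(3K)^k$, $\theta_k=m_k(1+p/2)^k$ are all admissible. By the first inequality of Lemma \ref{gain}, $N(D_0(Km_k)^{1/\rho})\ge6K\theta_k$ with probability at least $1/2$. Comparing this with (\ref{spaced}) as $k\to\infty$, we obtain
\[\gamma\ge\rho\left(1+\frac{\log(1+p/2)}{\log(3K)}\right)>\rho\,,\]
which ends the proof of Theorem \ref{dich}. \qed

\section{Proof of Theorem \ref{high}}\label{proof3}

The inequality $\gamma_d>\rho_d$ is part of Theorem \ref{dich}. For the other assertions, Theorem \ref{exist} allows us to work with the Gaussian walk $S_i=X_i$. A nonempty finite set of times is said to be \emph{increasing} if $X$ is non decreasing on it. In this section, $c$ and $C$ are absolute constants.

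\subsection{Proof of the inequality $\gamma_d<1/2$}
It is enough to treat the case $d=2$. We show that at each scale, a long increasing set must either bend or leave a gap. The idea of turning the absence of straight runs into a gain in an exponent appears in \cite{ab}, and Lemma \ref{bend} below is an elementary, time ordered relative of Pemantle's theorem \cite{pe} that planar Brownian motion covers no segment.

For $v\in[0,\infty)^2$, set $\Phi(v)=2(v_1+v_2)-|v|$. This function is positively homogeneous and superadditive, and $|v|\le\Phi(v)\le2|v|$. For an increasing set $A$, let $\Delta(A)=X_{\max A}-X_{\min A}$. If $A\subset(0,M]$, let $A_1,\dots,A_{\nu(A)}$ be its nonempty intersections with the intervals $(j-1,j]$, in chronological order, and set
\[D(A)=\Phi(\Delta(A))-\sum_j\Phi(\Delta(A_j))\ge0\,.\]

\begin{lemma}\label{bend}
With probability tending to $1$ as $M\to\infty$, the oscillation of $X$ over $[0,M]$ is at most $M$ and every increasing set $A\subset(0,M]$ satisfies $\nu(A)\le M^{1/4}$ or $D(A)\ge1/M$.
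\end{lemma}
\begin{proof}
With probability tending to $1$, the oscillation of $X$ is at most $M$ over $[0,M]$ and at most $\log M$ over each block, and $V(M,M^{1/10})\le M^{1/4}$ by Lemma \ref{occup}. We work on this event. If $|\Delta(A)|\le M^{1/10}$, then $X(A)$ lies in a square with side $M^{1/10}$ and $\nu(A)\le M^{1/4}$.

Assume now that $|\Delta(A)|>M^{1/10}$ and $D(A)<1/M$. Let $P$ be the polygonal line through the points $X_{\min A_j}$, $X_{\max A_j}$, taken in chronological order, and let $\lambda$ be its length. Its edges are the vectors $\Delta(A_j)$ and some gaps $g_j\in[0,\infty)^2$ between them. The definition of $\Phi$ gives
\[D(A)\ge\sum_j|g_j|+\big(\lambda-|\Delta(A)|\big)\,.\]
Hence all the edges have length at most $\log M$. Moreover, $P$ is contained in the ellipse with major axis $\lambda$ whose foci are the ends of $P$, and the semi-minor axis of this ellipse is $\frac12(\lambda^2-|\Delta(A)|^2)^{1/2}\le1$. The orthogonal projection of $P$ on its chord is monotone, since all edges lie in $[0,\infty)^2$. So $X$ passes within distance $1+\log M$ of every point of the chord, in the order of these points.

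Set $r=2\log M$ and move each end of the chord to a nearest point of $\mathbb{Z}^2$. Along the new segment, starting from its first end, mark points $z_1,\dots,z_m$ at successive distances $4r$, where $m=\lfloor M^{1/11}\rfloor$. Then $X$ visits the closed discs with radius $r$ and centres $z_1,\dots,z_m$, in this order and before time $M$. There are at most $CM^4$ possible segments.

Fix one of them. From any point of the $i$-th disc, Brownian motion reaches distance $M$ from $z_{i+1}$ before hitting the next disc with probability at least $\log3/\log M$. It reaches this distance before time $M$ with probability at most $Ce^{-cM}$. So for large $M$, it avoids the next disc during a time $M$ with probability at least $1/\log M$. By the strong Markov property, the probability that such a set $A$ exists on our event is at most $CM^4(1-1/\log M)^{m-1}$, which tends to $0$.
\end{proof}

For $\beta>0$, define
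\[Z^\beta(i,j)=\max\{\#A-\beta\Phi(\Delta(A)):\ A\subset\{i+1,\dots,j\}\ \mbox{increasing}\}\,,\]
with $Z^\beta(i,i)=0$. Since $\Phi$ is nonnegative and superadditive, Lemma \ref{conc} applies to $Z^\beta$. Set $k=\lceil\log_2(4M)\rceil$, and fix $M$ so large that the event of Lemma \ref{bend} has probability at least $3/4$, that $2kM^{1/4}+2\le\sqrt M/2$ and that $2kM\le M^2$. Consider the property
\begin{equation}\label{ind}
h:=M^{-3}\beta\sqrt n\ge1\qquad\mbox{and}\qquad\p(Z^\beta(0,n)\ge h)\le1/2\,.
\end{equation}
It holds for $n=1$ and $\beta=2M^3$. Assume that it holds for $(n,\beta)$ and let us prove it for $(Mn,\beta')$, where $\beta'=(1-M^{-4})\beta$. The new threshold is $h'=(1-M^{-4})\sqrt M\,h$.

By Lemma \ref{conc}, with probability at least $3/4$, we have $Z^\beta((j-1)n,jn)<2kh$ for all $j\le M$. Hence with probability at least $1/2$, this holds together with the event of Lemma \ref{bend} for the Brownian motion $(n^{-1/2}X_{nt})$. Let $A\subset\{1,\dots,Mn\}$ be increasing, and let $\nu$ and $D$ be the quantities attached to $A/n$ for this rescaled process. Splitting $A$ along the $M$ segments, we obtain
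\[\#A-\beta'\Phi(\Delta(A))<2kh\nu-\beta\sqrt n\,D+2M^{-4}\beta\,M\sqrt n=h\,(2k\nu-M^3D+2)\,.\]
Either $\nu\le M^{1/4}$, or $D\ge1/M$ and $\nu\le M$. In both cases the right hand side is at most $h\sqrt M/2\le h'$. This proves (\ref{ind}) for $(Mn,\beta')$.

So (\ref{ind}) holds with $n=M^j$ and $\beta=2M^3(1-M^{-4})^j$, for all $j\ge0$. Now $L_n$ is at most $Z^\beta(0,n)$ plus $2\beta$ times the oscillation of $X$ over $[0,n]$. Hence $L_n\le C\beta\sqrt n$ with probability at least $1/4$, and Theorem \ref{exist} gives
\[\gamma_2\le\frac12+\frac{\log(1-M^{-4})}{\log M}<\frac12\,.\]

\subsection{Proof of the lower bound in (\ref{asym})}
We may assume that $d$ is large. A sequence of positive numbers is said to be \emph{lacunary} if each of its terms is at least $1+1/d$ times the previous one.

\begin{lemma}\label{comb}
Every nonempty finite set $A\subset\R$ contains points $t$, $t+s_1,\dots,t+s_k$ and $t-s'_1,\dots,t-s'_{k'}$ such that $(s_i)$ and $(s'_i)$ are lacunary and
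\[\#A\le\Big(\frac2{1-1/d}\Big)^{k+k'}\,.\]
\end{lemma}
\begin{proof}
Set $A_0=A$. If $\#A_j\ge2$, let $[a,b]$ be its convex hull and divide it into $d$ open intervals of equal length. One of them contains at most $\#A_j/d$ points. Removing it leaves a left part of $A_j$ which contains $a$ and a right part which contains $b$, at distance at least $(b-a)/d$ from each other. Let $A_{j+1}$ be the larger part, and record the one of $a$, $b$ which belongs to the other part. Then $\#A_{j+1}\ge\frac12(1-1/d)\#A_j$.

The procedure stops at a singleton $\{t\}$, and the number of recorded points is the number of steps. If $b$ is recorded at some step and $b'>t$ is recorded later, then $b-b'\ge(b-a)/d\ge(b'-t)/d$. Hence the distances from $t$ to the recorded points on its right form a lacunary sequence. The same holds on its left.
\end{proof}

Cover $[1,n]$ by the cells $[(1+d^{-3})^j,(1+d^{-3})^{j+1}]$, $0\le j<J$, where $J\le Cd^3\log n$. Consider $k$ cells which contain the successive terms of some lacunary sequence. If the $i$-th of them has left end $x_i$, then the gap which separates it from the previous one (or from $0$ if $i=1$) has length at least $x_i/(2d)$. Both cells adjacent to this gap have length at most $x_i/d^3$.

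Let $B$ be a linear Brownian motion. Let $O_i$ be its oscillation over the $i$-th cell, divided by the square root of the length of this cell, and set $O_0=0$. Let $\zeta_i$ be its increment over the $i$-th gap, normalised in the same way. These variables are independent, the $\zeta_i$'s are standard Gaussian, and $O_1,\dots,O_k$ have a fixed law with finite exponential moments. If $0\le B_{s_1}\le\dots\le B_{s_k}$ for some times $s_i$ in the respective cells, then $\zeta_i\ge-2(O_{i-1}+O_i)/d$ for all $i$. Since $\p(\zeta_i\ge-y)\le e^y/2$ for $y\ge0$, this event has probability at most
\[2^{-k}\,\e\exp\Big(\frac4d\sum_{i\le k}O_i\Big)\le2^{-k}e^{Ck/d}\,.\]
The corresponding event for the $d$ independent coordinates of $X$ thus has probability at most $(C2^{-d})^k$.

Set $K=\lceil\log_2n/(d-5\log_2d)\rceil$ and assume that $L_n>(2/(1-1/d))^K$. Apply Lemma \ref{comb} to a longest increasing subsequence and discard some of the points it provides, so that $k+k'=K$. There are $n$ choices for $t$, and at most $\binom{2J}K\le(Cd^4)^K$ choices for the cells containing the $s_i$'s and the $s'_i$'s. The processes $(X_{t+s}-X_t)$ and $(X_t-X_{t-s})$ are independent Brownian motions. Therefore
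\[\p\Big(L_n>\Big(\frac2{1-1/d}\Big)^K\Big)\le n\,(Cd^42^{-d})^K\le(C/d)^K\,,\]
which tends to $0$ as $n\to\infty$. It follows that $\gamma_d\le(1+C/d)/(d-5\log_2d)$, and this gives the first inequality in (\ref{asym}).

\subsection{Proof of the upper bound in (\ref{asym})}
Assume that $\p(L_n\ge l)\ge1/2$. Consider the time intervals $(0,n]$ and $((d^2+1)n,(d^2+2)n]$. Let $y_i$ be the sum of the oscillations of $X^i$ over these two intervals, divided by $d\sqrt n$. The mean of $\sum_iy_i$ is an absolute constant. Hence there is an absolute constant $C_0$ such that, with probability at least $1/8$, both intervals contain an increasing subsequence of length $l$ and $\sum_iy_i\le C_0$.

The increment of $X$ over the gap between the two intervals is independent of this event and of the $y_i$'s. It can be written as $d\sqrt n\,(\zeta_1,\dots,\zeta_d)$, where the $\zeta_i$'s are independent standard Gaussian variables. If $\zeta_i\ge y_i$ for all $i$, then the two subsequences can be concatenated. Since $\p(\zeta_i\ge y)\ge e^{-Cy}/2$ for $0\le y\le C_0$, we obtain
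\[\p\big(L_{(d^2+2)n}\ge2l\big)\ge c\,2^{-d}\,.\]
Repeating this trial on $\lceil2^d/c\rceil$ disjoint time intervals gives $\p(L_{Qn}\ge2l)\ge1/2$, for an integer $Q\le Cd^22^d$ which only depends on $d$. Starting from $n=l=1$, we get $\p(L_{Q^j}\ge2^j)\ge1/2$ for all $j$. By Theorem \ref{exist}, $1/\gamma_d\le\log_2Q\le d+2\log_2d+C$. \qed

\end{document}
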